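\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\eps}{\varepsilon}

\title{Bochner--Riesz means for Maass cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $n\ge2$ and $1\le p\le\infty$, we determine exactly which Bochner--Riesz means of the expansion in Maass cusp forms are uniformly bounded in $L^p$, on the principal congruence quotients of $SL_n(\R)/SO(n)$ of level at least two. The result also covers the modular surface, where the critical index for $L^1$ convergence is $2/3$.
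\end{abstract}

\maketitle

\section{Introduction}

The Bochner--Riesz problem asks how much an eigenfunction expansion has to be smoothed before it converges in $L^p$. For a nonnegative self-adjoint operator $L$, the means of order $\delta\ge0$ are the operators $(1-L/R^2)_+^\delta$, $R>0$. Throughout the paper we put
$$a=a(p)=|1/p-1/2|.$$
For the Laplacian on $\R^d$, $d\ge2$, and $p\ne2$, the conjectured condition for $L^p$ boundedness is $\delta>\max\{0,da-1/2\}$. This was established by Carleson and Sj\"olin \cite{CS} for $d=2$, and a proof for $d=3$ is given in the recent preprint \cite{OA}.

On a compact manifold of dimension $d$, Sogge \cite{S1,S2} proved sharp bounds for spectral clusters and deduced that the same condition suffices when $a\ge1/(d+1)$. At the critical index one has weak-type estimates; see Christ \cite{C} and Tao \cite{T}. For the Hermite operator, turning points produce a further exponent in the eigenfunction bounds, found by Koch and Tataru \cite{KT}. They also produce a further obstruction to summability, found by Lee and Ryu \cite{LR}.

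On symmetric spaces of noncompact type, an $L^p$ multiplier with $p\neq2$ must be holomorphic \cite{ClS}, which rules out Bochner--Riesz means of every order. On noncompact arithmetic quotients the Eisenstein series cause a similar difficulty, since they give an open set of $L^p$ eigenvalues for $1<p<2$ \cite{JW}. Cusps also obstruct Sogge's cluster estimate, as pointed out by Anker, Germain and L\'eger \cite{AGL}. The results on Riesz means in \cite{P} concern quotients of infinite volume and bounded geometry.

In this paper we solve the Bochner--Riesz problem for the expansion in cusp forms. Let $S=SL_n(\R)/SO(n)$, let $\Gamma\subset SL_n(\Z)$ have finite index, and let $L$ be the nonnegative Laplacian on $X=\Gamma\backslash S$. We write $L^p_\cusp$ for the space of functions in $L^p(X)$ whose constant terms along all proper rational parabolic subgroups vanish. The space $L^2_\cusp$ has an orthonormal basis of bounded eigenfunctions, $L\phi_j=\lambda_j^2\phi_j$, the Maass cusp forms. Set
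$$
S_R^\delta f=\sum_j\Big(1-\frac{\lambda_j^2}{R^2}\Big)_+^\delta\langle f,\phi_j\rangle\phi_j .
$$
Let $r=n-1$, $d=\dim S=n(n+1)/2-1$ and $Q=(n^3-n)/6$, and define
\begin{equation}\label{index}
\delta(p)=Qa+\mu(p),\qquad
\mu(p)=\max\Big\{\frac{r-1}{2}a,\ \frac{2r}{3}a-\frac16,\ ra-\frac12\Big\}.
\end{equation}
Denote by $\Gamma(N)$ the principal congruence subgroup of level $N$. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$, $1\le p\le\infty$ and $p\ne2$.
\begin{enumerate}
\item[(i)] If $\delta\ge\delta(p)$, then the operators $S_R^\delta$ are bounded on $L^p_\cusp$, uniformly in $R$.
\item[(ii)] Suppose that $n=2$, or that $\Gamma\subset\Gamma(N)$ for some $N\ge2$. Then the condition $\delta\ge\delta(p)$ is also necessary.
\end{enumerate}
\end{theorem}

It follows that $S_R^{\delta(p)}f\to f$ in $L^p$ for every $f\in L^p_\cusp$ with $p<\infty$. For $p=\infty$ the same holds if $f$ is continuous and vanishes at infinity. Note that the estimate at the critical index is of strong type, even for $p=1$. On the modular surface,
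$$\delta(p)=\max\{a,\ 5a/3-1/6\},\qquad \delta(1)=2/3,$$
whereas on compact surfaces the $L^1$ index is $1/2$. To our knowledge, the critical index had not been determined for any of these quotients or any $p\ne2$. If $n\ge3$ and $\Gamma$ lies in no $\Gamma(N)$ with $N\geq2$, for example if $\Gamma=SL_n(\Z)$, we prove sufficiency only.

Part (i) rests on a cuspidal version of Sogge's estimate. Let $\Pi_\lambda$ be the projection onto the span of the $\phi_j$ with $\lambda\le\lambda_j<\lambda+1$. Put $q_*=2(n+2)/n$. Let $\cL_q(\lambda)=(\log\lambda)^{1/q}$ if $q=q_*$, and $\cL_q(\lambda)=1$ otherwise.

\begin{theorem}\label{cluster}
For $2<q\le\infty$ and $\lambda\ge2$,
$$\|\Pi_\lambda\|_{L^2(X)\to L^q(X)}\le C\lambda^{\delta(q)}\cL_q(\lambda).$$
For the groups in Theorem \ref{main}(ii), the exponent $\delta(q)$ cannot be lowered.
\end{theorem}

The closest earlier work concerns sup-norms of individual forms. Brumley and Templier \cite{BT} showed that cusp forms on $GL_n$ take large values high in the cusp, with an exponent cubic in $n$, and related these values to the Toda lattice. For upper bounds on cusp forms and Whittaker functions, see Blomer, Harcos and Maga \cite{BHM} and Felber and T\'oth \cite{FT}.

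Let us describe the proof. Cuspidality acts as a confining potential: at frequency $\lambda$ it keeps the Iwasawa coordinates $y_1,\dots,y_r$ essentially below $\lambda$. The region where all $y_i\sim\lambda$ has volume $\lambda^{-Q}$, which accounts for the term $Qa$. There the Laplacian reduces to Toda operators on $\R^r$, and the turning point estimates of Koch, Tataru and Zworski \cite{KTZ} supply the term $\mu(p)$. To prove (i), we decompose the multiplier as in \cite{C,T} and cut the decomposition at a distance comparable to $\log R$. A confinement inequality is also combined with a cluster estimate, to control the long-range part of the Hermite means, by Chen, Li, Ward and Yan \cite{CLWY}.

For (ii), we follow concentrated waves from the top of the cusp down to the bulk of $X$. In higher rank these waves do not spread in the flat directions. We therefore continue beyond the Siegel set, until the thin horospherical shell carrying the wave almost fills $X$. The main point is that the shell hardly meets itself up to that time (Lemma \ref{overlap}).

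Section 2 contains the auxiliary results. Theorems \ref{cluster} and \ref{main} are proved in Sections 3 and 4, and Section 5 treats more general multipliers.

\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the large parameters. Let $U$ be the group of upper unitriangular matrices, and let $\fa=\{H\in\R^n:\sum H_i=0\}$, identified with its dual. The positive roots are $e_i-e_j$ with $i<j$, of height $j-i$. The simple roots are $\alpha_i=e_i-e_{i+1}$, and $\rho$ is half the sum of the positive roots. Thus
$$\alpha_i(\rho)=1,\qquad 2\rho=\sum_i i(n-i)\alpha_i,\qquad \sum_{\alpha>0}\operatorname{ht}\alpha=2|\rho|^2=Q .$$
Each $z\in S$ is represented uniquely as $ue^H$, with $u\in U$ and $H=H(z)\in\fa$. The volume element is $e^{-2\rho(H)}du\,dH$. We normalize the metric so that
\begin{equation}\label{lap}
e^{-\rho}Le^{\rho}=-\Delta_H+|\rho|^2+A(H),\qquad A(H)=-2\sum_{\alpha>0}e^{2\alpha(H)}X_\alpha^2,
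\end{equation}
where the $X_\alpha$ are the left-invariant vector fields on $U$ given by the elementary matrices. Let $U_i\subset U$ be the normal subgroup with roots $e_j-e_k$, $j\le i<k$. A function $f$ is cuspidal if, for all $\gamma\in SL_n(\Z)$ and all $i$, the periodic function $u\mapsto f(\gamma uz)$ on $U_i$ has mean zero for almost every $z$.

The upper bounds in Theorems \ref{main} and \ref{cluster} pass from a subgroup of finite index to $\Gamma$. When proving them, we therefore assume that $\Gamma$ is normal in $SL_n(\Z)$ and torsion-free. Put $\cN=(\Gamma\cap U)\backslash U$. For $H_0\in\fa$, let
$$B_s=\{|H-H_0|<s\},\qquad Z_s=Z_s(H_0)=\cN\times B_s .$$
By reduction theory \cite{B}, each Siegel set $\cN\times\{H:\min_i\alpha_i(H)\ge-C\}$ maps to $X$ with bounded multiplicity, and for large $C$ its translates by $\Gamma\backslash SL_n(\Z)$ cover $X$. So we can fix a family of centres $H_0$, all with $\alpha_i(H_0)\ge-C$, such that the translates of the sets $Z_1(H_0)$ cover $X$. For each fixed $s$, the translates of the sets $Z_s(H_0)$ have bounded overlap.

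In the next three lemmas, $\lambda\ge2$, $F$ is a smooth function on $\cN\times\fa$, and $F_j=(\lambda^{-2}L)^jF$. The first is a quantitative form of the classical argument for the decay of cusp forms.

\begin{lemma}\label{confine}
Let $V$ be one of the groups $U_1,\dots,U_r,[U,U]$. Suppose that $F$ has mean zero on every $V$-orbit in $\cN$, and that $e^{\alpha(H_0)}\ge M$ for all roots $\alpha$ of $V$. Then for every $k\ge1$,
$$\|F\|_{L^2(Z_s)}\le C_{k,s}(\lambda/M)^k\sum_{j=0}^k\|F_j\|_{L^2(Z_{s+1})}.$$
\end{lemma}

\begin{proof}
The orbits form a compact family of compact connected manifolds, whose tangent spaces are spanned by the $X_\alpha$ with $\alpha$ a root of $V$. Poincar\'e's inequality on the orbits, followed by Caccioppoli's inequality, gives
$$\|F\|_{L^2(Z_s)}\lesssim M^{-1}\|\nabla F\|_{L^2(Z_s)}\lesssim\frac\lambda M\sum_{j=0}^1\|F_j\|_{L^2(Z_{s+1/k})}.$$
Since $V$ is normal in $U$, the mean over orbits is an average of left translations, and so it commutes with $L$. We may therefore iterate.
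\end{proof}

Put
$$m_F(H)=e^{-2\rho(H)}\int_\cN|F(ue^H)|^2du,\qquad D(H)=\prod_{\alpha>0}(\lambda+e^{\alpha(H)}).$$

\begin{lemma}\label{point}
We have
$$|F(ue^H)|^2\lesssim D(H)\,\lambda^r\sum_{j=0}^d\int_{|H'-H|\le1/\lambda}m_{F_j}(H')\,dH'.$$
\end{lemma}

\begin{proof}
By interior elliptic estimates on $S$, the left side is at most $C\lambda^d\sum_j\int|F_j|^2$, where the integral is over the ball in $S$ of radius $1/\lambda$ about $ue^H$. The points of this ball have the form $uu'e^{H'}$, with $|H'-H|\le1/\lambda$ and with entries $|u'_\alpha|\lesssim e^{\alpha(H)}/\lambda$. Given $u_1\in U$, we count the $\gamma\in U(\Z)$ for which $u'=u^{-1}\gamma u_1$ obeys these bounds, choosing the entries of $\gamma$ in order of height. This shows that the ball maps to $\cN\times\fa$ with multiplicity $\lesssim\prod_\alpha(1+e^{\alpha(H)}/\lambda)=\lambda^{r-d}D(H)$.
\end{proof}

\begin{lemma}\label{virial}
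Let $n\ge3$, and suppose that
$$\|F\|_{L^2(Z_3)}+\lambda^{-1}\|(L-\lambda^2)F\|_{L^2(Z_3)}\le1.$$
Then $\int_{|H'-H|\le1/\lambda}m_F(H')\,dH'\lesssim\lambda^{-2/3}$ for all $H\in B_1$.
\end{lemma}

\begin{proof}
We use a Morawetz identity. Let $g$ be $e^{-\rho}F$ times a cutoff in $C_c^\infty(B_3)$ equal to $1$ on $B_2$, and let $G=(-\Delta_H+A-\lambda^2)g$. In $L^2(du\,dH)$ we have
$$\|g\|\lesssim1,\qquad\|G\|\lesssim\lambda,\qquad\|\nabla_Hg\|^2+\langle Ag,g\rangle\lesssim\lambda^2.$$
For a real smooth function $\Theta$ on $\fa$, integration by parts gives
\begin{align*}
&\operatorname{Re}\langle G,\,2\nabla\Theta\cdot\nabla_Hg+(\Delta\Theta)g\rangle\\
&\qquad=2\int\Theta''(\nabla_Hg,\nabla_H\bar g)-\frac12\int(\Delta^2\Theta)|g|^2-\langle(\nabla\Theta\cdot\nabla_HA)g,g\rangle .
\end{align*}
The last term is $O(\|\nabla\Theta\|_\infty\langle Ag,g\rangle)$. Hence, for convex $\Theta$,
\begin{equation}\label{mor}
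-\int(\Delta^2\Theta)|g|^2\lesssim\lambda^2\|\nabla\Theta\|_\infty+\lambda\|\Delta\Theta\|_\infty .
\end{equation}

Choose a radial convex function $\Theta_0$ on $\R^2$, smooth away from $0$, equal to $-|x|^2\log|x|$ near $0$ and affine in $|x|$ for large $|x|$. Then $-\Delta^2\Theta_0$ is $8\pi$ times the Dirac mass, plus a bounded function. Let $\varphi_\lambda=\lambda^2\varphi(\lambda\,\cdot)$, where $\varphi\in C_c^\infty(\R^2)$ is nonnegative and equals $1$ on the unit disc. Let $x$ denote two orthonormal coordinates on $\fa$ centred at $H$, and take
$$\Theta=\varrho^2\Theta_0(\cdot/\varrho)*\varphi_\lambda,\qquad\varrho=\lambda^{-2/3}.$$
Then $|\nabla\Theta|\lesssim\varrho$ and $|\Delta\Theta|\lesssim\varrho\lambda$. So \eqref{mor} yields $\int\varphi_\lambda|g|^2\lesssim\varrho^{-2}+\varrho\lambda^2\lesssim\lambda^{4/3}$, which implies the lemma.
\end{proof}

We next recall the estimates of \cite[Theorems 1 and 2, Corollary 1]{KTZ}. Let $W$ be smooth and real on $\R^r$. Let $g$ have fixed compact support and frequencies $O(1/h)$, up to negligible errors, and suppose that
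\begin{equation}\label{quasi}
\|g\|_2+h^{-1}\|(-h^2\Delta+W-1)g\|_2\lesssim1 .
\end{equation}
Suppose also that $W\ne1$ on the support of $g$, or that $r\ge2$ and $\nabla W\ne0$ there. Then
\begin{equation}\label{ktz}
\|g\|_q\lesssim h^{-\mu(q)}\cL_q(1/h),\qquad2\le q\le\infty .
\end{equation}
The constant is uniform for $W$ in a bounded subset of $C^\infty$, given a lower bound for $|W-1|$ or $|\nabla W|$ respectively.

\begin{lemma}\label{toda}
Let $V=\sum_ic_ie^{2\alpha_i}$ with $c_i\ge0$, and let $2\le q\le\infty$ satisfy $ra(q)<2$. Then, uniformly in $H_0$ and in the $c_i$,
$$\|g\|_{L^q(B_2)}\lesssim\lambda^{\mu(q)}\cL_q(\lambda)\big(\|g\|_{L^2(B_3)}+\lambda^{-1}\|(-\Delta+V-\lambda^2)g\|_{L^2(B_3)}\big).$$
\end{lemma}

\begin{proof}
Put $h=1/\lambda$ and $W=h^2V$. By Caccioppoli's inequality, we may assume that $g$ is supported in $B_{5/2}$ and satisfies \eqref{quasi}. If $W\ge2$ on $B_3$, Kato's inequality bounds $(1-h^2\Delta)|g|$ from above by a function of $L^2$ norm $O(h)$. Sobolev's inequality then gives $\|g\|_q\lesssim h^{1-ra}$, which suffices.

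Otherwise $W$ is bounded in $C^\infty(B_3)$. By ellipticity, the part $g'$ of $g$ with frequencies above $C/h$ satisfies $\|(1-h^2\Delta)g'\|_2\lesssim h$, so it obeys the same bound. Since $\rho\cdot\nabla W=2W$, the gradient of $W$ is bounded below where $W\ge1/4$. If $r\ge2$, a partition of unity and \eqref{ktz} finish the proof.

If $r=1$, it remains to treat a neighbourhood of the zero of $W-1$. Langer's substitution $\zeta\zeta'^2=W-1$, $G=|\zeta'|^{1/2}g$, gives $-h^2G''+\zeta G=O_{L^2}(h)$. The unitary semiclassical Fourier transform of $G$ is therefore $e^{i\xi^3/3h}$ times a function bounded in $H^1$. Large $\xi$ are handled by ellipticity as before, and van der Corput's lemma gives $|G(\zeta)|\lesssim(h^{2/3}+|\zeta|)^{-1/4}$. Integrating this bound proves the lemma.
\end{proof}

The following lemma handles the short-range part of a multiplier.

\begin{lemma}\label{local}
Let $p\ne2$. There is $\kappa<\delta(p)$ with the following property. If $R\ge1$, $j\ge0$, and $F$ is an even function with $\operatorname{supp}\widehat F\subset[-2^j,2^j]$ and $\|(1+|t|)^dF\|_2\le2^{-j/2}$, then
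$$\|F(\sqrt L/R)\|_{L^p(X)\to L^p(X)}\lesssim e^{C2^j/R}\,2^{j\kappa}.$$
\end{lemma}

\begin{proof}
The norm on $L^2$ is at most $\|F\|_\infty\lesssim1$. By finite propagation speed \cite{CGT}, the operator is convolution on $S$ with a radial kernel supported in the ball of radius $\varrho=2^j/R$. This ball has volume $\lesssim\varrho^de^{C\varrho}$. The spherical Plancherel density is $O(|\xi|^{d-r})$, so the kernel has $L^2$ norm $\lesssim R^{d/2}2^{-j/2}$. Its $L^1$ norm is therefore $\lesssim e^{C\varrho}2^{j(d-1)/2}$, and interpolation gives $\kappa=(d-1)a$. For $n\ge3$ we have $d-1\le Q$ and $\mu(p)>0$, so this suffices.

For $n=2$ we also use the restriction theorem on the hyperbolic plane \cite{CH}. It states that the spectral measure of $(L-|\rho|^2)^{1/2}$ on $S$ at the point $t$ maps $L^{6/5}$ to $L^6$ with norm $\lesssim\min\{t^2,t^{1/3}\}$. So our convolution maps $L^{6/5}(S)$ to $L^2(S)$ with norm $\lesssim R^{2/3}2^{-j/2}$. By H\"older's inequality on balls of $S$,
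$$\|F(\sqrt L/R)f\|_{L^{6/5}(B(z,\varrho))}\lesssim e^{C\varrho}2^{j/6}\|f\|_{L^{6/5}(B(z,2\varrho))}.$$
Raising this to the power $6/5$ and integrating over $z\in X$ gives a bound of the same form on $L^{6/5}(X)$. Interpolation and duality give $\kappa=\max\{a/2,2a-1/2\}<\delta(p)$.
\end{proof}

The last two lemmas are needed for Theorem \ref{main}(ii). The group $\Gamma_1=GL_n(\Z)$ acts on $S=\{g:\det g=\pm1\}/O(n)$. Let $\Gamma_\infty$ be its upper triangular subgroup, and give $[U]=U(\Z)\backslash U$ total mass one. For a bounded set $\Omega\subset\fa$, put
$$N_\Omega(z)=\#\{\gamma\in\Gamma_\infty\backslash\Gamma_1:H(\gamma z)\in\Omega\}.$$
For a permutation $w$, let $\Sigma_w=\{\alpha>0:w\alpha<0\}$. Langlands' constant term formula \cite{L} states that, if all $\alpha_i(\Lambda)>1$,
$$\int_{[U]}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_1}e^{(\Lambda+\rho)(H(\gamma ue^H))}du=\sum_we^{\Lambda(wH)+\rho(H)}\prod_{\alpha\in\Sigma_w}\mathbf c(-\Lambda(w\alpha)).$$
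Here $\mathbf c(s)=\zeta^*(s)/\zeta^*(s+1)$, and $\zeta^*$ is the completed Riemann zeta function. We have $\mathbf c(s)=\int_0^\infty e^{-st}d\nu(t)$, where, with Euler's function $\varphi$,
\begin{equation}\label{nu}
d\nu(t)=2\sum_{1\le m<e^t}\frac{\varphi(m)}m\,(1-m^2e^{-2t})^{-1/2}\,dt .
\end{equation}
Write $H_{w,t}=w(H+\sum_{\alpha\in\Sigma_w}t_\alpha\alpha)$. Uniqueness of Laplace transforms of positive measures gives
\begin{equation}\label{const}
\int_{[U]}N_\Omega(ue^H)\,du=\sum_w\int1_\Omega(H_{w,t})\,e^{\rho(H-H_{w,t})}\prod_{\alpha\in\Sigma_w}d\nu(t_\alpha).
\end{equation}

\begin{lemma}\label{overlap}
Let $n\ge3$, $\theta=Q/(n-2)$, $0<\eta<1/2$ and $1\le Y^\theta\le1/\eta$. Let $\Omega$ be the $\eta$-neighbourhood of a segment which is parallel to $\rho$ and lies within a bounded distance of $-\rho\log Y$. Then for $H\in\Omega$,
$$\int_{[U]}\big(N_\Omega(ue^H)-1\big)\,du\lesssim(\log1/\eta)^C\,(Y^\theta\eta)^{1/2}.$$
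\end{lemma}

The shell $[U]\times\Omega$ has volume about $(Y^\theta\eta)^{n-2}$ when the segment has unit length. So the lemma gives information until this volume is almost one.

\begin{proof}
The term $w=1$ in \eqref{const} equals $1$. Fix $w\ne1$, and write $\Sigma=\Sigma_w$ and $\sigma=w^{-1}\rho$, so that $\sum_{\alpha\in\Sigma}\alpha=\rho-\sigma$. We define a linear form $\beta$ on $\fa$. If $\Sigma$ contains all positive roots, $\beta$ is the height. Otherwise some simple root is missing from $\Sigma$. We then let $\beta$ be $0$ on that root and $1$ on the other simple roots. In both cases $1\le\beta\le\operatorname{ht}$ on $\Sigma$, and in the second case also $\beta\le n-2$ on $\Sigma$. Put $\beta(\Sigma)=\sum_{\alpha\in\Sigma}\beta(\alpha)\le Q$.

We claim that there are disjoint sets $I_1,I_2\subset\Sigma$, each linearly independent in $\fa/\R\sigma$, such that
\begin{equation}\label{claim}
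k:=|I_1|+|I_2|\ge2\beta(\Sigma)/\theta .
\end{equation}

Let us first deduce the lemma. If $H_{w,t}\in\Omega$, then $e^{\rho(H-H_{w,t})}\lesssim1$ and
$$\sum t_\alpha\alpha=(\rho-\sigma)\log Y+O(1).$$
Applying $\beta$ gives $\sum t_\alpha\le\beta(\Sigma)\log Y+O(1)$. Moreover, the image of $\sum t_\alpha\alpha$ in $\fa/\R\sigma$ lies in a fixed ball of radius $\eta$. After enlarging this ball by a constant factor, we may replace $\nu$ by its average over translations of size at most $\eta$. By \eqref{nu}, the averaged density has $L^2$ norm $\lesssim e^t(\log1/\eta)^{1/2}$ on $[t,t+1]$.

Divide the domain of integration into $O((\log1/\eta)^C)$ unit cubes. In each cube, fix the variables outside $I_1\cup I_2$. The sections of the admissible set in the $I_1$ variables have measure $O(\eta^{|I_1|})$, and likewise for $I_2$. By Schur's test, its indicator function defines a bilinear form on $L^2\times L^2$ of norm $O(\eta^{k/2})$. The term indexed by $w$ is therefore
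$$\lesssim(\log1/\eta)^CY^{\beta(\Sigma)}\eta^{k/2}\le(\log1/\eta)^C(Y^\theta\eta)^{k/2}.$$
Since $k\ge1$, the lemma follows.

\smallskip
\noindent\textbf{Proof of \eqref{claim}.}
Let $n=3$, so that $\theta=4$. At most one positive root is parallel to $\sigma$, and if $\Sigma$ is a single simple root then $\sigma$ is the other one. For $|\Sigma|=1,2,3$ we have $\beta(\Sigma)=1,2,4$, and we can take $k=1,1,2$.

Now let $n\ge4$. By the matroid union theorem \cite{O}, the largest possible $k$ is the minimum of $|\Sigma\setminus\Sigma'|+2\operatorname{rank}\Sigma'$ over all $\Sigma'\subset\Sigma$, with ranks taken in $\fa/\R\sigma$. View $\Sigma'$ as a graph on $\{1,\dots,n\}$, with $s$ components. Its rank is $n-s-\iota$, where $\iota=1$ if the coordinates of $\sigma$ sum to zero on every component, and $\iota=0$ otherwise. With $l=|\Sigma\setminus\Sigma'|$, we must show that
\begin{equation}\label{comb}
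\beta(\Sigma)\le\theta\,(l/2+n-s-\iota).
\end{equation}
If $s=1$, the right side is at least $\theta(n-2)=Q$. The same is true if $\Sigma$ contains all positive roots, because then
$$l\ge\binom n2-\binom{n-s+1}2=(s-1)(n-s/2)\ge2(s-1).$$

We may thus assume that $s\ge2$ and $\beta\le n-2$ on $\Sigma$. The identity
$$n^3-n-12(n-2)^2=(n-3)(n-4)(n-5)+12$$
shows that $\theta\ge2(n-2)$. So each edge contributes at most $\theta/2$ to $\beta(\Sigma)$. Consider a component with $m$ vertices, $m_i$ of which lie in $\{1,\dots,i\}$. The heights of its edges sum to at most
$$\sum_{i=1}^{n-1}m_i(m-m_i)\le g(m):=\frac{m^3-m}6+(n-m)\frac{m^2}4 .$$
The function $g$ is convex on $[3,n]$, and $g(n)=(n-2)\theta$. Also $g(3)=(9n-11)/4\le3\theta/2$; here we use $\theta=5$ for $n=4$ and $\theta\ge2(n-2)$ for $n\ge5$. Hence every component with $m\ge2$ contributes at most $(m-3/2)\theta$. If there are $s'$ such components, then
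$$\beta(\Sigma)\le\theta\,(l/2+n-s-s'/2).$$
This proves \eqref{comb} unless $\iota=1$ and $s'\le1$.

In that case each isolated vertex $i$ has $\sigma_i=0$. So there is exactly one such vertex, $s=2$, and $n\ge5$ is odd. The right side of \eqref{comb} is $Q-\theta+l\theta/2$, which suffices if $l\ge2$. If $l=1$, at least $n-2$ edges at $i$ are missing from $\Sigma$. Their heights sum to at least the first $n-2$ terms of $1+1+2+2+\cdots$, that is, to at least $(n-1)^2/4\ge\theta/2$. So \eqref{comb} holds again. Finally, $l=0$ is impossible. Indeed, $i$ would then belong to no inversion of $w$, so $w$ would fix $i=(n+1)/2$ and preserve $\{1,\dots,i-1\}$. The other vertices could not form a single component.
\end{proof}

Finally, we need wave packets for the Toda operator
$$\cT=-h^2\Delta+W\quad\text{on }\fa,\qquad W(x)=Q^{-1}\sum_ii(n-i)e^{2\alpha_i(x)} .$$
We have $W(s\rho)=e^{2s}$ and $\nabla W(s\rho)=4Q^{-1}e^{2s}\rho$. Hence the Hamiltonian $|\xi|^2+W(x)$ has the orbit $x=-\rho\log\cosh(2t/|\rho|)$, of energy $1$. Let $(x_0,\xi_0)$ be the point of this orbit at time $0$ or at time $2$. Let $x(t,\xi)$ be the position at time $t$ of the orbit starting from $(x_0,\xi)$. Fix an even $\chi\in C_c^\infty(\{|x|<1\})$ with $\chi\ge0$ and $\chi=1$ near $0$. Fix a small $\eps>0$, and put $h_1=h^{1/2-\eps}$. Part (a) below is the usual coherent state construction; see \cite{CR}.

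\begin{lemma}\label{packet}
Let $h$ be small, $T\sim\log(1/h)$, $\eta\le h^{\eps}$ and $|\xi-\xi_0|,|\xi'-\xi_0|\le\eta$.
\begin{enumerate}
\item[(a)] For $-2\le t\le T+2$ there are uniformly bounded smooth functions $\Phi_\xi(t)$, supported in $\{|x-x(t,\xi)|\le h_1\}$, such that $\|(ih\partial_t-\cT)\Phi_\xi\|_2=O(h^\infty)$ and
$$\Phi_\xi(0,x)=e^{i\xi\cdot(x-x_0)/h}\chi\big((x-x_0)/\sqrt h\big).$$
\item[(b)] If $|t-T|,|t'-T|\le2$, then $|x(t,\xi)-x(t,\xi_0)|\lesssim T\eta$ and
$$|t-t'|+|\xi-\xi'|\lesssim|x(t,\xi)-x(t',\xi')|+T|\rho(\xi-\xi')| .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Along the central orbit, each $\alpha_i(\dot x)$ tends to $-2/|\rho|$ and the force decays exponentially. Continuity up to a large fixed time, and a bootstrap afterwards, give $\alpha_i(x(t,\xi))\le C-ct$ for $\xi$ near $\xi_0$. So all derivatives of $W$ are $O(e^{-ct})$ within unit distance of $x(t,\xi)$.

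(a) Write $(x_t,\xi_t)$ for the orbit and $z=(x-x_t)/\sqrt h$. Let $\dot A_t=|\xi_t|^2-W(x_t)$ with $A_0=0$. The substitution $\Phi=e^{i(A_t+\xi_t\cdot(x-x_t))/h}\phi(t,z)$ turns $ih\partial_t\Phi=\cT\Phi$ into $i\partial_t\phi=(-\Delta+V_t)\phi$, where
$$V_t(z)=h^{-1}\big(W(x_t+\sqrt hz)-W(x_t)-\sqrt h\,\nabla W(x_t)\cdot z\big).$$
Replace $V_t$ by $\chi(\sqrt hz)V_t$, and solve with $\phi(0)=\chi$. The derivatives of order $k$ of this potential are $O(e^{-ct}\langle z\rangle^{(2-k)_+})$.

Let $M_k(t)$ be the sum of the $L^2$ norms of all products of at most $k$ components of $\nabla$ and $z+2it\nabla$ applied to $\phi$. These operators commute with $i\partial_t+\Delta$. The energy estimate therefore gives $|M_k'|\lesssim e^{-ct}\langle t\rangle^{k+1}M_k$, so each $M_k$ is bounded. Thus $\phi$ is bounded, and its Schwartz seminorms grow at most polynomially in $t$. Multiplying $\phi$ by $\chi(h^\eps z)$ produces an error $O(h^\infty)$ and gives $\Phi_\xi$.

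(b) By Gronwall's inequality, $\partial_\xi x$ and $\partial_\xi^2x$ are $O(\langle t\rangle)$, and $\partial_\xi\dot x=O(1)$. This gives the first assertion. The matrix $J(t)=\partial_\xi x(t,\xi_0)$ solves $\ddot J=-2W''J$ with $J(0)=0$ and $\dot J(0)=2I$. Now $W''(s\rho)=e^{2s}W''(0)$, and $\rho$ is an eigenvector of $W''(0)$. So $J$ is diagonal in a fixed orthonormal basis containing $\rho/|\rho|$.

Each diagonal entry is a nonzero solution of an equation $\ddot y=O(e^{-ct})y$. It therefore equals $c_1t+c_2+o(1)$ with $(c_1,c_2)\ne(0,0)$, and is bounded away from zero for large $t$. We have
\begin{align*}
x(t,\xi)-x(t',\xi')={}&x(t,\xi_0)-x(t',\xi_0)+J(t)(\xi-\xi')\\
&+O(T\eta)\big(|t-t'|+|\xi-\xi'|\big).
\end{align*}
The first difference on the right is parallel to $\rho$ and has length comparable to $|t-t'|$. Projecting onto $\rho^\perp$ and onto $\R\rho$ gives the second assertion.
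\end{proof}

\section{Proof of Theorem \ref{cluster}}

Let $f=\Pi_\lambda f$ with $\|f\|_2=1$. The functions $f_j=(\lambda^{-2}L)^jf$ and $f_j'=\lambda^{-1}(L-\lambda^2)f_j$ lie in the range of $\Pi_\lambda$ and have norms $O_j(1)$. This range is invariant under $SL_n(\Z)$, so it is enough to estimate $f$ on the union of the sets $Z_1(H_0)$. Put
$$y_i=e^{\alpha_i(H_0)}\gtrsim1,\qquad y=\max_iy_i,\qquad\eps=1/(6Q).$$
Note that $D\lesssim(\lambda+y)^Q$ on $B_1$. We divide the centres into three classes.

\smallskip
\noindent\textbf{Case 1: $y>\lambda^{1+\eps}$.}
If $y=y_i$, then Lemma \ref{confine} applies to each $f_j$ with $V=U_i$ and $M\sim y$. By Lemma \ref{point}, $|f|\lesssim y^{Q/2}\lambda^{r/2}(\lambda/y)^k\lesssim1$ on $Z_1$ for large $k$. As $X$ has finite volume, these sets contribute $O(1)$ to $\|f\|_q$.

\smallskip
\noindent\textbf{Case 2: $y\le\lambda^{1+\eps}$, and $y_iy_{i+1}\le\lambda^{1+\eps}$ for some $i$.}
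Here $r\ge2$. There are $i(n-i-1)\ge r-1$ positive roots which involve both $\alpha_i$ and $\alpha_{i+1}$. Each of them satisfies $\lambda+e^{\alpha(H_0)}\lesssim\lambda^{(1+\eps)(\operatorname{ht}\alpha-1)}$. Hence $D\lesssim\lambda^{(1+\eps)(Q-r+1)}$, and Lemmas \ref{point} and \ref{virial} give
$$|f|^2\lesssim\lambda^{(1+\eps)(Q-r+1)+r-2/3}\le\lambda^{Q+1/2}\quad\text{on }Z_1 .$$
Interpolating with $\|f\|_2=1$, we see that these sets contribute $\lesssim\lambda^{(Q+1/2)a}\le\lambda^{\delta(q)}$.

\smallskip
\noindent\textbf{Case 3: all other centres.}
Let $f^\circ$ be the mean of $f$ over the orbits of $[U,U]$. Every nonsimple positive root has $e^{\alpha(H_0)}\gtrsim\lambda^{1+\eps}$. So Lemmas \ref{confine} and \ref{point} give $|f-f^\circ|\lesssim1$ on $Z_1$. (For $n=2$ we have $f=f^\circ$.) Expand
$$f^\circ(ue^H)=e^{\rho(H)}\sum_kg_k(H)\,e^{2\pi i(k_1u_{12}+\dots+k_ru_{n-1,n})},$$
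where $k$ runs over a lattice. By \eqref{lap}, $L$ acts on $g_k$ as
$$-\Delta_H+|\rho|^2+8\pi^2\sum_ik_i^2e^{2\alpha_i(H)}.$$

Suppose first that $ra(q)<2$. Lemma \ref{toda}, Minkowski's inequality and Parseval's identity give
\begin{equation}\label{mixed}
\|m_{f_j^\circ}^{1/2}\|_{L^q(B_2)}\lesssim\lambda^{\mu(q)}\cL_q(\lambda)\big(\|f_j\|_{L^2(Z_3)}+\|f'_j\|_{L^2(Z_3)}\big).
\end{equation}
In $\int|f^\circ|^{q-2}|f^\circ|^2$, estimate the first factor by Lemma \ref{point}, integrate the second over $\cN$, and apply H\"older's inequality in $H$. This yields
$$\|f^\circ\|_{L^q(Z_1)}\lesssim(\lambda+y)^{Qa}\sum_{j=0}^d\|m_{f_j^\circ}^{1/2}\|_{L^q(B_2)} .$$
For $q=\infty$ the same bound is immediate from Lemma \ref{point}. Insert \eqref{mixed}. If $y>\lambda$, use Lemma \ref{confine} with $k=Q$ to absorb the factor $(y/\lambda)^{Qa}$. We obtain
$$\|f^\circ\|_{L^q(Z_1)}\lesssim\lambda^{\delta(q)}\cL_q(\lambda)\sum_{j=0}^{d+Q}\big(\|f_j\|_{L^2(Z_4)}+\|f'_j\|_{L^2(Z_4)}\big).$$
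The sets $Z_4$ have bounded overlap and $\ell^2\subset\ell^q$, so summing over the centres gives the required estimate.

If $ra(q)\ge2$, choose $q_1<q$ with $ra(q_1)=3/2$, so that $\mu(q_1)=1$. Lemma \ref{point}, H\"older's inequality, \eqref{mixed} for $q_1$, and the same use of Lemma \ref{confine} give
$$|f^\circ|\lesssim\lambda^{Q/2+r/q_1+1}=\lambda^{\delta(\infty)}\quad\text{on }Z_1.$$
The estimate thus holds for $q_1$ and for $\infty$. Since $\delta$ is affine in $1/q$ between these exponents, it holds for $q$. Sharpness of the exponent is shown at the end of the next section. \qed

\section{Proof of Theorem \ref{main}}

\subsection*{Proof of (i)}
For bounded $R$, the assertion follows from the boundedness of the $\phi_j$. Let $R$ be large, and put $F(t)=(1-t^2)_+^\delta$. Write $F=\sum_{j\ge0}F^{(j)}$ by means of an even smooth dyadic partition of unity on the Fourier side, with $\widehat{F^{(j)}}$ supported in $[-2^j,2^j]$. As in \cite{C,T}, for every $M$,
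\begin{equation}\label{pieces}
|F^{(j)}(t)|\le C_M2^{-j\delta}\big(1+2^j\big|1-|t|\big|\big)^{-M}.
\end{equation}
Let $J$ be the largest integer with $2^J\le cR\log R$. Since $\kappa<\delta$, Lemma \ref{local} gives
$$\sum_{j\le J}\|F^{(j)}(\sqrt L/R)\|_{p\to p}\lesssim\sum_{j\le J}e^{C2^j/R}2^{j(\kappa-\delta)}\lesssim1+R^{Cc+\kappa-\delta}.$$
This is bounded if $c$ is small.

Let $G=\sum_{j>J}F^{(j)}$, let $\Pi$ be the projection onto $L^2_\cusp$, and let $q=\max\{p,p'\}$. By \eqref{pieces}, $|G(t/R)|\lesssim(R\log R)^{-\delta}(1+|t-R|)^{-M}$ for $t\ge0$. Summing Theorem \ref{cluster} over unit intervals, we get
$$\|G(\sqrt L/R)\Pi\|_{2\to q}=\|G(\sqrt L/R)\Pi\|_{q'\to2}\lesssim R^{\delta(q)-\delta}(\log R)^{-\delta}\cL_q(R).$$
This is bounded even for $q=q_*$, because
$$\delta(q_*)=\frac{2Q+r-1}{2(r+3)}\ge\frac{r+1}{2(r+3)}=\frac1{q_*}.$$
Since $L^q\subset L^2\subset L^{q'}$, we conclude that $\|S_R^\delta f\|_p\lesssim\|f\|_p$ for all $f\in L^p\cap L^2_\cusp$.

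It remains to approximate. Convolving $f\in L^p_\cusp$ with a smooth, compactly supported radial kernel gives a cuspidal function which is rapidly decreasing together with all its derivatives \cite[Chapter I]{MW}. By Theorem \ref{cluster}, its expansion converges uniformly. So the span of the $\phi_j$ is dense in $L^p_\cusp$ for $p<\infty$, and also in the space of continuous cuspidal functions vanishing at infinity. This proves (i) and the convergence statements in the introduction. \qed

\subsection*{Proof of (ii)}
Suppose that the $S_R^\delta$ are uniformly bounded on $L^p_\cusp$.

\smallskip
\noindent\textbf{Step 1: cuspidal Poincar\'e series.}
We choose an integer $\ell$ and a unitary representation $\tau$ of $\Gamma_1$ with finite image, trivial on $\Gamma$ and on $-I$. If $n=2$, take $\ell=1$ and $\tau=\det$. Otherwise let $\ell$ be a prime dividing $N$, and let $\tau$ come from a cuspidal representation of $GL_n(\mathbb F_\ell)$ with trivial central character. Such a representation exists by \cite{Gr}, since a faithful character of the cyclic group $\mathbb F_{\ell^n}^\times/\mathbb F_\ell^\times$ has $n$ distinct Galois conjugates. Put
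$$\psi(u)=e^{2\pi i(u_{12}+\dots+u_{n-1,n})/\ell}.$$
Cuspidal representations are generic \cite{Ge}. So in both cases there is a unit vector $\mathbf e$ with $\tau(u)\mathbf e=\psi(u)\mathbf e$ for $u\in U(\Z)$.

If a vector-valued function satisfies $F(\gamma z)=\tau(\gamma)F(z)$ for all $\gamma\in\Gamma_1$, then its components are cuspidal. For $n=2$ this holds because $F$ is odd. For $n\ge3$ it holds because the constant term along $U_i$ is fixed by $\tau(U_i(\Z))$. These functions form the range of a self-adjoint projection, given by an average over a finite group, which commutes with $L$ and is bounded on every $L^p$. We shall use the hypothesis only on this range. By duality we may therefore assume that $1\le p<2$.

For $v\in C_c^\infty(\fa)$, let $\tilde v(ue^H)=\psi(u)e^{\rho(H)}v(H)\mathbf e$, and define
$$\cP v(z)=\sum_{\gamma\in U(\Z)\backslash\Gamma_1}\tau(\gamma)^{-1}\tilde v(\gamma z).$$
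This function transforms by $\tau$, and it is smooth with compact support on $X$. If $\operatorname{supp}v\subset\Omega$ and $1\le s\le2$, then H\"older's inequality and unfolding give
\begin{equation}\label{upperP}
\|\cP v\|_s^s\lesssim\int|v(H)|^se^{(s-2)\rho(H)}\int_{[U]}N_\Omega(ue^H)\,du\,dH .
\end{equation}

If $H\in\Omega$ and $N_\Omega(ue^H)=1$, then
$$\cP v(ue^H)=e^{\rho(H)}v(H)\sum_m\psi(mum^{-1})\tau(m)^{-1}\mathbf e,$$
where $m$ runs over the diagonal sign matrices. Only $m$ and $-m$ give the same character of $U$, so the sum is a fixed nonzero trigonometric polynomial in $u$. Suppose that, for every $H\in\Omega$, the set of $u\in[U]$ with $N_\Omega(ue^H)>1$ has sufficiently small measure. Unfolding over the set $\{N_\Omega=1\}$ then gives
\begin{equation}\label{lowerP}
\|\cP v\|_1\gtrsim\int|v(H)|e^{-\rho(H)}dH .
\end{equation}

\smallskip
\noindent\textbf{Step 2: propagation.}
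From now on we regard functions on $\fa$ as functions of $x$, where $H=\rho\log(1/h)+H_1+x$. By \eqref{lap}, there is a fixed $H_1$ such that
$$L_h\cP=\cP\cT,\qquad L_h=h^2(L-|\rho|^2).$$
For $b\in C_c^\infty(-2,2)$, $E\sim1$ and $0\le T\lesssim\log(1/h)$, put
\begin{align*}
K_{b,T}(s)&=\int b(t-T)e^{-it(s-E)/h}dt,\\
v^\xi_{b,T}&=\int b(t-T)e^{itE/h}\Phi_\xi(t)\,dt .
\end{align*}
By \eqref{const} and \eqref{upperP}, $\cP$ has $L^2$ operator norm at most $h^{-C}$ on functions supported in $\{|H|\lesssim\log(1/h)\}$. Duhamel's formula and Lemma \ref{packet}(a) thus give, with errors in $L^2$,
\begin{equation}\label{duhamel}
\begin{aligned}
K_{b,T}(\cT)\Phi_\xi(0)&=v^\xi_{b,T}+O(h^\infty),\\
K_{b,T}(L_h)\cP\Phi_\xi(0)&=\cP v^\xi_{b,T}+O(h^\infty).
\end{aligned}
\end{equation}

For a Schwartz function $G$ we have the subordination formula
$$G(L)=c_\delta\int_0^\infty(\partial^{\delta+1}G)(t)\,t^\delta S^\delta_{\sqrt t}\,dt$$
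on cuspidal functions, where $\partial^{\delta+1}$ is the Weyl derivative. The operator $K_{b,T}(L_h)$ corresponds to $G(t)=e^{-iT\zeta}\widehat b(\zeta)$, with $\zeta=h(t-|\rho|^2)-E/h$. Here $|\partial^{\delta+1}G(t)|\lesssim h^{\delta+1}\langle T\rangle^C\langle\zeta\rangle^{-\delta-2}$ and $t\lesssim h^{-2}\langle\zeta\rangle$. Our hypothesis therefore implies
\begin{equation}\label{subord}
\|K_{b,T}(L_h)\cP f\|_p\lesssim h^{-\delta}\langle T\rangle^C\|\cP f\|_p .
\end{equation}

\smallskip
\noindent\textbf{Step 3: three test functions.}
Fix a nonzero, even, nonnegative $b\in C_c^\infty(-1,1)$, so that $\widehat b\gtrsim1$ on $[-1,1]$. Let $\mu_1,\mu_2,\mu_3$ be the three terms of the maximum in \eqref{index}. We associate with them the widths $\eta=h^{1/2}$, $h^{1/3}$ and $h^{3\eps}$ respectively. In powers $h^{C\eps}$, the constant $C$ will not depend on $\eps$.

Let $k\in\{1,2,3\}$ and $T\sim\log(1/h)$. We claim that there are $E\sim1$ and $f,v\in C_c^\infty(\fa)$ with the following properties. The function $f$ is supported in $\{|x|\lesssim1\}$. The function $v$ is supported within $C\eta h^{-\eps}$ of the segment $\{x(t,\xi_0):|t-T|\le2\}$. Finally,
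\begin{gather}
K_{b,T}(L_h)\cP f=\cP v+O(h^\infty),\qquad\|v\|_2\ge h^C,\label{t1}\\
\|f\|_p\lesssim h^{\mu_k-C\eps}\|v\|_2,\qquad\|v\|_\infty\lesssim h^{-C\eps}\eta^{-(r-1)/2}\|v\|_2 .\label{t2}
\end{gather}
To choose $E$ we use the pigeonhole principle. If $\|(\cT-1)g\|_2\lesssim\omega\|g\|_2$ with $h\le\omega=o(1)$, then for some $E=1+O(\omega)$,
\begin{equation}\label{pigeon}
\|1_{[E-h,E+h]}(\cT)g\|_2\gtrsim(h/\omega)^{1/2}\|g\|_2 .
\end{equation}

For $k=1$, take the starting point with $\xi_0\ne0$, and let $f=v^{\xi_0}_{b,0}$ and $v=v^{\xi_0}_{b*b,T}$. Apply \eqref{pigeon} to $g=\Phi_{\xi_0}(0)$ with $\omega=h^{1/2}$. Together with \eqref{duhamel}, this gives $\|v\|_2\gtrsim h^{(r+1)/4}$ and \eqref{t1}. The speed of the orbit is bounded below at the relevant times. Hence $|f|,|v|\lesssim h_1$ and $\|f\|_p\lesssim h_1^{1+(r-1)/p}$, and \eqref{t2} follows.

For $k=2,3$, let
$$f=\int\chi\Big(\frac{\xi-\xi_0}\eta\Big)\Phi_\xi(0)\,d\xi=\eta^r\,\widehat\chi\Big(\frac{\eta(x-x_0)}h\Big)\Phi_{\xi_0}(0).$$
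Then $\|f\|_2\sim(\eta h)^{r/2}$ and $\|f\|_p\lesssim(h/\eta)^{ra}\|f\|_2$.

For $k=2$, start from the turning point $(x_0,\xi_0)=(0,0)$, and let $v=\int\chi(\xi/\eta)v^\xi_{b,T}\,d\xi$. We may use \eqref{pigeon} with $g=f$ and $\omega=h^{2/3}$, so
$$\|v\|_2\gtrsim h^{1/6}\|f\|_2\sim h^{1/6+2r/3}.$$
Fix $x$ and $\rho(\xi)$. By Lemma \ref{packet}(b), the pairs $(t,\xi)$ contributing to $v(x)$ form a set of diameter $O(h_1)$ in a space of dimension $r$. Hence $\|v\|_\infty\lesssim\eta h_1^r$, and the claim follows.

For $k=3$, take $\xi_0\ne0$. Let $v$ be the integral of $\chi((\xi-\xi_0)/\eta)v^\xi_{b,T}$ over those $\xi$ whose energy $E_\xi=|\xi|^2+W(x_0)$ satisfies $|E_\xi-E|\le h_1$. The omitted $\xi$ contribute $O(h^\infty)$ to \eqref{duhamel}. This follows from the spectral theorem, since $\|(\cT-E_\xi)^M\Phi_\xi(0)\|_2\lesssim h^{M/2}$ for every $M$. By \eqref{pigeon} with $g=f$ and $\omega=\eta$,
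$$\|v\|_2\gtrsim h^{1/2}\|f\|_2\gtrsim h^{(r+1)/2+C\eps}.$$
Since $\xi_0$ is a nonzero multiple of $\rho$, any two retained momenta satisfy $|\rho(\xi-\xi')|\lesssim h_1+\eta|\xi-\xi'|$. By Lemma \ref{packet}(b), the pairs $(t,\xi)$ contributing to $v(x)$ form a set of diameter $O(Th_1)$. Hence $\|v\|_\infty\lesssim(Th_1)^{r+1}$. This completes the proof of the claim.

\smallskip
\noindent\textbf{Step 4: conclusion.}
If $n\ge3$, define $Y$ by $Y^\theta\eta=h^{2\eps}$. If $n=2$, let $Y$ be a small constant. In both cases $Y^Q\eta^{r-1}\gtrsim h^{C\eps}$. Choose $T\sim\log(1/h)$ so that $x(T,\xi_0)=-\rho\log(Y/h)$.

In the variable $H$, the function $v$ is then supported in a tube $\Omega$ of width $C\eta h^{-\eps}$, parallel to $\rho$ and within a bounded distance of $-\rho\log Y$. If $n\ge3$, Lemma \ref{overlap} shows that \eqref{lowerP} applies for small $h$. If $n=2$, it applies because $e^{\alpha_1}>1$ on $\Omega$, so that $N_\Omega\le1$. By \eqref{t2},
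$$\|\cP v\|_p\gtrsim\|\cP v\|_1\gtrsim Y^{Q/2}\frac{\|v\|_2^2}{\|v\|_\infty}\gtrsim h^{C\eps}\|v\|_2 .$$

On the other hand, the support of $f$ corresponds to a subset of a Siegel set, so the counting function in \eqref{upperP} is bounded for $f$. Therefore
$$\|\cP f\|_p\lesssim h^{Qa}\|f\|_p\lesssim h^{Qa+\mu_k-C\eps}\|v\|_2 .$$
Combining these estimates with \eqref{subord} and \eqref{t1}, and letting $h\to0$, we obtain $\delta\ge Qa+\mu_k-C\eps$. Since $\eps$ and $k$ are arbitrary, $\delta\ge\delta(p)$. \qed

\medskip
Finally, suppose that Theorem \ref{cluster} held with an exponent smaller than $\delta(q)$. As $\kappa<\delta(q)$, the proof of (i) would then apply to some $\delta<\delta(q)$. For the groups in (ii) this is impossible, which proves the last assertion of Theorem \ref{cluster}.

\section{Extensions}

The same estimates give a sharp theorem for compactly supported multipliers. In contrast with the situation on $L^p(S)$, a finite number of derivatives is enough.

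\begin{theorem}
Let $1\le p\le\infty$, $p\ne2$ and $s>\delta(p)+1/2$. For every even $F\in H^s(\R)$ supported in $[-1,1]$,
$$\sup_{R>0}\|F(\sqrt L/R)f\|_p\le C\|F\|_{H^s}\|f\|_p,\qquad f\in L^p_\cusp .$$
For the groups in Theorem \ref{main}(ii), this fails when $s<\delta(p)+1/2$.
\end{theorem}

\begin{proof}
We may assume that $R\ge2$ and $\|F\|_{H^s}=1$. Decompose $F=\sum F^{(j)}$ as in Section 4. Since $F$ has compact support, for each $M$ the functions $G_j=\langle t\rangle^MF^{(j)}$ satisfy $\|G_j\|_2\lesssim2^{-js}$ and $\|G_j'\|_2\lesssim2^{j(1-s)}$. By Lemma \ref{local}, the terms with $2^j\le R$ have norms $O(2^{j(\kappa+1/2-s)})$ on $L^p$, and these are summable.

For $2^j>R$,
$$\sum_{m\ge0}\ \sup_{m\le t\le m+1}|G_j(t/R)|^2\lesssim R\|G_j\|_2^2+\|G_j\|_2\|G_j'\|_2\lesssim2^{j(1-2s)} .$$
Let $q=\max\{p,p'\}$. Theorem \ref{cluster} and the Cauchy--Schwarz inequality give
$$\|F^{(j)}(\sqrt L/R)\Pi\|_{2\to q}\lesssim R^{\delta(q)+\eps}2^{j(1/2-s)} .$$
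For small $\eps$, the sum over $2^j>R$ is bounded, and we conclude as in Section 4. The last assertion follows from Theorem \ref{main}(ii), because $(1-t^2)_+^\delta\in H^s$ whenever $\delta\geq0$ and $\delta>s-1/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGL} J.-P. Anker, P. Germain and T. L\'eger, Spectral projectors on hyperbolic surfaces, arXiv:2306.12827.
\bibitem{BHM} V. Blomer, G. Harcos and P. Maga, Analytic properties of spherical cusp forms on $GL(n)$, J. Anal. Math. 140 (2020).
\bibitem{B} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem{BT} F. Brumley and N. Templier, Large values of cusp forms on $GL_n$, Selecta Math. 26 (2020).
\bibitem{CS} L. Carleson and P. Sj\"olin, Oscillatory integrals and a multiplier problem for the disc, Studia Math. 44 (1972).
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Differential Geom. 17 (1982).
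\bibitem{CLWY} P. Chen, J. Li, L. A. Ward and L. Yan, Weak-type endpoint bounds for Bochner--Riesz means for the Hermite operator, arXiv preprint, 2018.
\bibitem{CH} X. Chen and A. Hassell, Resolvent and spectral measure on non-trapping asymptotically hyperbolic manifolds II, Ann. Inst. Fourier 68 (2018).
\bibitem{C} M. Christ, Weak type endpoint bounds for Bochner--Riesz multipliers, Rev. Mat. Iberoamericana 3 (1987).
\bibitem{ClS} J.-L. Clerc and E. M. Stein, $L^p$-multipliers for noncompact symmetric spaces, Proc. Nat. Acad. Sci. USA 71 (1974).
\bibitem{CR} M. Combescure and D. Robert, Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow, Asymptot. Anal. 14 (1997).
\bibitem{FT} G. Felber and D. T\'oth, Bounds on Whittaker functions for $GL(n)$, arXiv:2609.06501.
\bibitem{Ge} S. I. Gelfand, Representations of the full linear group over a finite field, Mat. Sb. 83 (1970).
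\bibitem{Gr} J. A. Green, The characters of the finite general linear groups, Trans. Amer. Math. Soc. 80 (1955).
\bibitem{JW} L. Ji and A. Weber, $L^p$ spectrum and heat dynamics of locally symmetric spaces of higher rank, arXiv:1005.2988.
\bibitem{KT} H. Koch and D. Tataru, $L^p$ eigenfunction bounds for the Hermite operator, Duke Math. J. 128 (2005).
\bibitem{KTZ} H. Koch, D. Tataru and M. Zworski, Semiclassical $L^p$ estimates, Ann. Henri Poincar\'e 8 (2007).
\bibitem{L} R. P. Langlands, \emph{Euler Products}, Yale University Press, 1971.
\bibitem{LR} S. Lee and J. Ryu, Bochner--Riesz means for the Hermite and special Hermite expansions, Adv. Math. 400 (2022).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral Decomposition and Eisenstein Series}, Cambridge University Press, 1995.
\bibitem{OA} OpenAI, Bochner--Riesz multipliers in three dimensions, preprint, 2026.
\bibitem{O} J. Oxley, \emph{Matroid Theory}, 2nd ed., Oxford University Press, 2011.
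\bibitem{P} E. Papageorgiou, Riesz means on locally symmetric spaces, arXiv:2006.11045.
\bibitem{S1} C. D. Sogge, On the convergence of Riesz means on compact manifolds, Ann. of Math. 126 (1987).
\bibitem{S2} C. D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, J. Funct. Anal. 77 (1988).
\bibitem{T} T. Tao, Weak-type endpoint bounds for Riesz means, Proc. Amer. Math. Soc. 124 (1996).
\end{thebibliography}

\end{document}
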